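\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{defn}{Definition}
\newtheorem*{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}

\title{Unmarked Length Rigidity for Three Analytic Scatterers}
\author{Claude}
\date{Autonomous unpublished manuscript}

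\begin{abstract}
Consider the billiard outside three real analytic, strictly convex scatterers in the plane. Suppose that no line meets all three, and that the closest pair of scatterers is unique. We prove that the table is determined up to isometry by the unmarked list of pairs (number of reflections, length) of its periodic orbits. No symmetry is assumed, and apart from the shortest orbit, arbitrary coincidences between lengths are allowed. For such tables, this answers a question of De Simoi, Kaloshin and Leguil \cite{DKL} when each length comes with its number of reflections.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection*{Motivation and Main Results}
A \emph{table} $\cD$ is a finite collection of disjoint compact convex sets $O_j\subset\R^2$, called \emph{scatterers}, whose boundaries are real analytic and have positive curvature, and such that no line meets three of them. A periodic billiard orbit $\gamma$ in their complement has a number of reflections $n(\gamma)$ and a length $L(\gamma)$. The \emph{period--length spectrum} of $\cD$ is the collection of pairs
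\[ (n(\gamma),L(\gamma)), \]
counted with multiplicity, as $\gamma$ ranges over the primitive periodic orbits. It does not record which scatterers an orbit visits, or in what order. We will show that the geometry can nevertheless be recovered from it.

\begin{thm}\label{thm:main}
Let $\cD$ be a table with three scatterers, and suppose that the least distance between two scatterers is attained by only one pair. If a table $\wt\cD$ has the same period--length spectrum as $\cD$, then an isometry of the plane carries $\cD$ to $\wt\cD$.
\end{thm}

\begin{rem}\label{rem:mult}
The orbits with two reflections correspond to the pairs of scatterers. Hence $\wt\cD$ also has three scatterers and a unique closest pair, at the same distance. This is our only use of multiplicities. The hypothesis is equivalent to equality of the zeta functions $\prod_\gamma(1-z^{n(\gamma)}e^{-sL(\gamma)})^{-1}$.
\end{rem}

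Theorem \ref{thm:main} belongs to the study of length spectrum rigidity. A closed negatively curved surface is determined by its lengths marked by homotopy classes \cite{Croke,Otal}, but not by its unmarked lengths \cite{Vig}. Local unmarked results were recently obtained near hyperbolic surfaces \cite{Humbert} and near metrics with exponentially separated lengths \cite{DDMO}. For a table, the \emph{marked length spectrum} attaches each length to the full sequence of scatterers visited. It determines the Lyapunov exponents of periodic orbits \cite{BDKL}, and it determines a generic table with suitable axial symmetries \cite{DKL}. The latter paper also raises the unmarked problem.

\begin{prob}[{\cite[Section 7]{DKL}}]\label{prob}
Can an analytic table be recovered from its length spectrum without the marking?
\end{prob}

Without symmetry, the closest earlier result is due to Osterman \cite{Ost}. For three scatterers, he showed that the marked length spectrum determines the billiard map near a homoclinic orbit up to analytic conjugacy, and that it determines the third scatterer if the other two are given. In Theorem \ref{thm:main} no scatterer is given, and the marking is replaced by a single integer, which exponentially many orbits share. We do not solve Problem \ref{prob} for lengths alone, and the following also remains open.

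\begin{question}
Does Theorem \ref{thm:main} hold when the closest pair is not unique, or when there are more than three scatterers?
\end{question}

The proof has two parts. In the first, we extract from the spectrum the normal form of the shortest orbit and the transition maps along two homoclinic orbits. The expansion of lengths near a homoclinic orbit follows \cite{BDKL,DKL,Ost}. The additional difficulty is to recognize the relevant orbits without a marking. In the second part, we show that these germs determine the table. The complexified invariant curves of the normal form are small holomorphic annuli in the space of complex lines. We prove that they belong to an analytic family which continues to infinite action, where it converges to a conformal map. The conformal maps coming from different pairs of scatterers glue to an automorphism of $\C$.

The use of holomorphic curves with boundary on the space of real geodesics goes back to LeBrun and Mason \cite{LM}. Our space of complex lines is a flat version of the transport twistor space of Bohr and Paternain \cite{BP}, and our annuli give complex solutions of the eikonal equation, as studied in \cite{MT}. Recovering a conformal structure before the metric is also the strategy of \cite{GLP}.

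\subsection*{Organization}
The remaining sections are arranged as follows.
\begin{itemize}
\item Section \ref{sec:prelim} recalls dispersing billiards, the space of lines, and the normal form, and gives a formula for the lengths of long orbits.
\item Section \ref{sec:outline} states five lemmas and deduces Theorem \ref{thm:main} from them.
\item Section \ref{sec:proof} proves these lemmas.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection*{Dispersing Billiards}
We identify the plane with $\C$. A table $(O_1,O_2,O_3)$ is in \emph{standard position} if the shortest segment from $O_1$ to $O_2$ is $[0,d]$ and $O_3$ lies below the real axis. This can always be arranged by an isometry. Reflecting in the line $\re x=d/2$ and exchanging the labels $1$ and $2$ gives the \emph{mirror table}, which is again in standard position.

A \emph{collision} with a scatterer has coordinates $(\alpha,\beta)$, where $\alpha$ is the angle of the outward normal and $\alpha+\beta$ is the angle of the outgoing ray. Time reversal is $(\alpha,\beta)\mapsto(\alpha,-\beta)$. Let $T$ be the billiard map, let $\rho$ be the radius of curvature, and put $\vartheta=\rho\sin\beta\,d\alpha$. Then $T^*\vartheta-\vartheta$ is the differential of the length of a flight, and $T$ preserves the area form $\rho\cos\beta\,d\alpha\wedge d\beta$. We use the following standard facts \cite{Morita,CM}.
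\begin{enumerate}[(D1)]
\item Every bi-infinite sequence of scatterers with distinct consecutive terms is the itinerary of exactly one trajectory. These trajectories form a uniformly hyperbolic set.
\item Call a curve of collisions \emph{increasing} if $d\beta/d\alpha\in[0,\infty]$. Unstable curves are increasing. Away from tangential collisions, $T$ maps increasing curves to curves with slope in $(1,\infty)$, and reverses their orientation.
\item On an increasing curve of collisions with $O_j$ which arrive from a fixed scatterer, the points going next to $O_{j-1}$ form an interval. So do those going to $O_{j+1}$, and the first interval precedes the second. Indices are taken mod $3$.
\end{enumerate}

\subsection*{Real and Complex Lines}
Let $v(\theta)=(\cos\theta,\sin\theta)$ and $v^\perp(\theta)=(-\sin\theta,\cos\theta)$. The oriented line $\{x\cdot v^\perp(\theta)=p\}$ has coordinates $(\theta,p)$. We allow these to be complex, extending the dot product bilinearly. If $\theta=\alpha+i\sigma$ with $\sigma\ne0$, then the line contains exactly one real point $x$, given by
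\begin{equation}\label{eqn:realpoint}
x\cdot v(\alpha)=-\frac{\im p}{\sinh\sigma},\qquad x\cdot v^\perp(\alpha)=\frac{\re p}{\cosh\sigma}.
\end{equation}

Let $x_1(\alpha)\in\partial O_1$ have outward normal $v(\alpha)$, and let $x_2(\alpha)\in\partial O_2$ have outward normal $-v(\alpha)$. With $H_j=x_j\cdot v$, we have
\[ x_j=H_jv+H_j'v^\perp,\qquad x_j'=\rho_jv^\perp,\qquad \rho_j=H_j+H_j'',\qquad \rho_1>0>\rho_2. \]
Define $\chi_j(\alpha,\beta)=(\alpha+\beta,\ x_j(\alpha)\cdot v^\perp(\alpha+\beta))$. Then
\begin{equation}\label{eqn:chi}
\chi_j^*(dp\wedge d\theta)=\rho_j\cos\beta\,d\alpha\wedge d\beta.
\end{equation}
We use $\chi_1$ to identify a collision with $O_1$ and its outgoing line. Let $\iota_j$ be the involution given by $\beta\mapsto-\beta$ in the chart $\chi_j$. It reflects a line at $O_j$ and reverses its direction. Near the real axis, $T^2=\iota_1\iota_2$.

\subsection*{The Normal Form and Homoclinic Orbits}

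\begin{lem}[Moser \cite{Moser}]\label{lem:moser}
Near the two collisions of the orbit $[0,d]$ there are analytic coordinates $(s,u)$ in which the area form is $ds\wedge du$, time reversal is $(s,u)\mapsto(u,s)$, and
\[ T(s,u)=(se^{-\tau(I)},ue^{\tau(I)}),\qquad I=su,\qquad \tau_0:=\tau(0)>0. \]
On $O_1$ we have, to first order,
\begin{equation}\label{eqn:linear}
\theta=A_ss-A_uu,\qquad p=-A_sx_ss+A_ux_uu,
\end{equation}
where $x_u<0<d<x_s$, $A_u>A_s>0$ and $A_sA_u(x_s-x_u)=1$.
\end{lem}

\begin{proof}
To first order, the lines through a point $x$ of the axis satisfy $p=-x\theta$. The map $\iota_j$ acts on $x$ by the projective involution fixing $x_j(0)$ and the center of curvature $c_j$. Both involutions exchange a pair of points $x_u\in(c_1,0)$ and $x_s\in(d,c_2)$, which give the unstable and stable directions. Requiring $\iota_1$ to exchange $s$ and $u$ gives $A_s(x_s-c_1)=A_u(x_u-c_1)$, and \eqref{eqn:linear} follows.

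Moser's theorem gives analytic symplectic coordinates with this linear part in which $T^2(s,u)=(se^{-2\tau(I)},ue^{2\tau(I)})$. The composition of $\iota_1$ with $(s,u)\mapsto(u,s)$ is symplectic, is tangent to the identity, and commutes with $T^2$. It therefore has the form $(se^{c(I)},ue^{-c(I)})$, and conjugating by a square root of this map makes $c=0$. The formula for $T$ then defines the coordinates on $O_2$.
\end{proof}

The same coordinates serve for the mirror table. We put
\[ \ell(I)=d+\int_0^I\tau. \]

A \emph{connection} is a trajectory homoclinic to the orbit $[0,d]$. A trajectory on the unstable branch $u<0$ moves upwards forever and never meets $O_3$. Thus a connection $e$ contains collisions $(0,u_0)$ and $(s_0,0)$ with $O_1$, where $u_0,s_0>0$. Once these are chosen, say $m$ steps apart, we call $e$ \emph{based}. Write $T^m(s,u)=(s^+,u^+)$ near $(0,u_0)$. By transversality, $I=su$ and $J=s^+u^+$ are coordinates there.

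In the normal coordinates, $\vartheta-\frac12(u\,ds-s\,du)$ has a primitive vanishing at the two periodic points. We modify lengths by its coboundary, which does not affect periodic orbits. Put $w=\frac12\log(s/u)$, so that $\frac12(u\,ds-s\,du)=I\,dw$. One step near $[0,d]$ then has modified length $\ell-I\tau$. The passage along $e$ has a modified length with differential $J\,dw^+-I\,dw$. Hence this length equals
\begin{equation}\label{eqn:passage}
Jw^+-Iw+\tfrac12(I\log I-I)+\tfrac12(J\log J-J)+G_e(I,J),
\end{equation}
where $G_e$ is analytic at $0$ and
\begin{equation}\label{eqn:dG}
dG_e=-\log u\,dI-\log s^+\,dJ.
\end{equation}
In particular, $G_e$ determines the germ of $T^m$.

Changing the base points replaces $(G_e,m)$ by
\begin{equation}\label{eqn:gauge}
\bigl(G_e+i\ell(I)+j\ell(J),\ m+i+j\bigr),\qquad i,j\in2\Z.
\end{equation}
We allow all such changes formally, even if the base points leave the chart. The following quantities do not depend on the base points.
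\begin{itemize}
\item The \emph{exit} $u(e)=u_0$ and the \emph{entry} $s(e)=s_0$, taken in $\R_{>0}/e^{2\tau_0\Z}$. Either one determines $e$.
\item The \emph{defect} $D(e)=G_e(0)-md$. It is the sum of $(\text{length}-d)$ over all flights of $e$.
\item The number $\kappa(e)=\partial_I\partial_JG_e(0)=-(u_0s_0\,\partial_uu^+)^{-1}\neq0$.
\end{itemize}
Only finitely many connections have a given value of $\kappa$. Indeed, if $u_0$ and $s_0$ lie in a fixed fundamental interval, then $|\partial_uu^+|$ grows exponentially with $m$ by (D1).

Let $e_1,\dots,e_k$ be based connections, indexed by $\Z/k$, and let $a_1,\dots,a_k$ be large even integers. Let $\gamma(a)$ be the periodic orbit whose itinerary makes $a_1$ steps between $O_1$ and $O_2$, follows $e_1$, makes $a_2$ such steps, follows $e_2$, and so on. We call the $a_i$ its \emph{gaps}.

\begin{lem}\label{lem:length}
The length of $\gamma(a)$ is the minimum over $0<I_i\le a_i^{-2}$ of
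\[ \cL=\sum_i\bigl[a_i\ell(I_i)+I_i\log I_i-I_i+G_{e_i}(I_i,I_{i+1})\bigr]. \]
There are constants $c_i>0$ such that, as all gaps tend to infinity, the minimizer satisfies $I_i\sim c_ie^{-\tau_0a_i}$, and
\begin{equation}\label{eqn:expansion}
L-nd=\sum_iD(e_i)-\sum_ic_ie^{-\tau_0a_i}+O\Bigl(\sum_ia_ie^{-2\tau_0a_i}\Bigr).
\end{equation}
\end{lem}

\begin{proof}
The function $\cL$ is strictly convex on the box. Its $i$th partial derivative is negative near $I_i=0$ and positive at $I_i=a_i^{-2}$, so the minimum is interior. By \eqref{eqn:dG}, the critical point equations are $I_i=s^+_{i-1}u_ie^{-a_i\tau(I_i)}$. They say exactly that the passages join up to a periodic orbit, and they give the asymptotics of $I_i$. During the $i$th gap $w$ decreases by $a_i\tau(I_i)$, so adding the lengths \eqref{eqn:passage} and $a_i(\ell-I_i\tau)$ gives $\cL$. Expanding $\cL-\sum I_i\partial_{I_i}\cL$ at the critical point gives \eqref{eqn:expansion}.
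\end{proof}

For $i,j\in\{1,2\}$, let $e_{ij}$ be the connection which meets $O_3$ exactly once, coming from $O_i$ and going to $O_j$. Time reversal exchanges $e_{12}$ and $e_{21}$. It fixes $e_{11}$ and $e_{22}$, which therefore meet $O_3$ perpendicularly. Let $\Gamma_1$ be the function $G_{e_{11}}$, based at the two collisions adjacent to $O_3$, so that $m=2$. Let $\Gamma_2$ be the same function for the mirror table; it describes $e_{22}$. Both functions are symmetric in $(I,J)$.

\section{Outline of the Proof of Theorem \ref{thm:main}}\label{sec:outline}

Put both tables in standard position, with $(O_1,O_2)$ the closest pair. Objects belonging to $\wt\cD$ carry a tilde. The first lemma is the only one which uses the spectrum.

\begin{lem}\label{lem:unmark}
After possibly replacing the tables by their mirrors, we have $\ell=\wt\ell$, $\Gamma_1=\wt\Gamma_1$ and $\Gamma_2=\wt\Gamma_2$ as germs at $0$.
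\end{lem}

To pass from these germs to the whole table, we use the following holomorphic curves. Write $w=\xi+iy$. For $\tau>0$, let $R$ be the rectangle $0\le\xi\le\tau$, $0\le y\le\pi$. We call the lines $\xi=0$ and $\xi=\tau$ \emph{side 1} and \emph{side 2}.

\begin{defn}
A \emph{bridge} between $O_1$ and $O_2$ is a $2\pi i$-periodic holomorphic map $F=(\theta,p)$, defined near the strip $0\le\xi\le\tau$, such that $F(\bar w)=\overline{F(w)}$ and the following hold. Here $\theta=\alpha+i\sigma$.
\begin{enumerate}[(B1)]
\item On side $j$ we have $p=x_j(\alpha)\cdot v^\perp(\theta)$.
\item The analytic function $\sigma/\sin y$ is positive on $R$.
\item Let $x(w)$ be the real point \eqref{eqn:realpoint} and let $q=x\cdot v(\theta)$. Then
\[ K=i\,\frac{p'+q\theta'}{\sinh\sigma} \]
has no zero in $R$ and is positive on $\partial R$.
\end{enumerate}
\end{defn}

By (B2), both $x$ and $K$ extend analytically across the lines $y\in\pi\Z$, where $q=-p'/\theta'$. For small $I>0$, let $F_I(w)$ be the line with normal coordinates
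\[ (s,u)=(\sqrt Ie^w,\sqrt Ie^{-w}),\qquad 0\le\xi\le\tau(I). \]

\begin{lem}\label{lem:bridges}
The maps $F_I$ extend to a family of bridges of widths $\tau(I)$, $0<I<I_*$, which is jointly analytic in $(w,I)$ and satisfies $dp\wedge d\theta=dw\wedge dI$. Moreover, $\ell(I)=d+\int_0^I\tau$ tends to infinity as $I\to I_*$.
\end{lem}

We next describe the end of this family. Let $\bbS=\{0\le\re W\le1\}$, and let $\bbH$ be the upper half-plane.

\begin{lem}\label{lem:limit}
Every sequence $I_k\to I_*$ has a subsequence, and numbers $y_k\in(0,\pi)$, for which the following hold in the coordinate $W=(w-iy_k)/\tau$.
\begin{enumerate}[(i)]
\item Both $y_k/\tau$ and $(\pi-y_k)/\tau$ equal $\frac1\pi\log\log\ell+O(1)$.
\item On compact subsets of $\bbS$, the functions $x$ and $\theta-i\log\ell$ converge with all derivatives to holomorphic functions $z$ and $\Theta$. We have $z'=2e^{i\Theta}$ and $\inf|z'|>0$. On side $j$ we have $z=x_j(\re\Theta)$, and $\re\Theta$ maps this side diffeomorphically onto $\R$.
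\item There is an arc in $\bbS$, joining the zeros of $\re\Theta$ on the two sides, which $z$ maps homeomorphically onto $[0,d]$.
\end{enumerate}
Furthermore, $I_*=\infty$, $\theta_I(0)$ decreases to $-\infty$, and $\Pi_{12}(I,y)=\theta_I(iy)$ is an analytic diffeomorphism from $(0,\infty)\times(0,\pi)$ onto $\bbH$.
\end{lem}

These two lemmas involve only two scatterers. After a rigid motion they apply to $(O_1,O_3)$, giving a function $\ell_{13}$ and a second diffeomorphism $\Pi_{13}$ onto $\bbH$. The germ $\Gamma_1$ controls the relative position of the two families.

\begin{lem}\label{lem:transition}
If $\ell=\wt\ell$ and $\Gamma_1=\wt\Gamma_1$, then $\ell_{13}=\wt\ell_{13}$ and
\[ \wt\Pi_{12}\circ\Pi_{12}^{-1}=\wt\Pi_{13}\circ\Pi_{13}^{-1}\quad\text{on }\bbH, \]
for suitable determinations of the angle of the shortest segment from $O_1$ to $O_3$ in the two tables.
\end{lem}

By analyticity, $\ell=\wt\ell$ on $(0,\infty)$. Apply Lemma \ref{lem:limit} to both tables along the same sequence. By (i), $(y_k-\wt y_k)/\tau$ is bounded, so after passing to a subsequence we may take $\wt y_k=y_k$. Fix the resulting limits $z$ and $\wt z$.

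\begin{lem}\label{lem:continue}
If $\ell=\wt\ell$ and $\Gamma_1=\wt\Gamma_1$, then the germ of $\wt z\circ z^{-1}$ along side 1 extends holomorphically to the universal cover of $\C\setminus O_1$. It agrees with the germ of $\wt z_3\circ z_3^{-1}$, for some limits $z_3$ and $\wt z_3$ associated with $(O_1,O_3)$ and $(\wt O_1,\wt O_3)$.
\end{lem}

We can now deduce Theorem \ref{thm:main}. Let $\Psi$ be the germ of $\wt z\circ z^{-1}$ along $[0,d]$ defined by the arc in (iii). By Lemma \ref{lem:continue}, it extends to the half-plane $\re x>0$. The bridges of the mirror table are the mirror images of the $F_I$, with real points parametrized by $w\mapsto\tau-\bar w$. Since $\Gamma_2=\wt\Gamma_2$, the same lemma therefore extends $\Psi$ to the half-plane $\re x<d$. So $\Psi$ is entire, and $\Psi\circ z=\wt z$ on $\bbS$.

Exchanging the tables gives an entire inverse, so $\Psi$ is affine. It maps $\partial O_j$ onto $\partial\wt O_j$ for $j=1,2$. It does so for $j=3$ as well, because $\Psi\circ z_3=\wt z_3$ near side 1 and hence everywhere. Finally, $d=\wt d$, so the similarity $\Psi$ is an isometry.

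\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We prove the five lemmas in order.

\begin{proof}[Proof of Lemma \ref{lem:unmark}]
\step{Step 1: Connections of least defect.} Let $(x_i)$ be a connection, with unit flight directions $v_i$. Let $(y_i)$ be a broken line with the same itinerary and with $y_i-x_i\to0$ at both ends. Using $|y_{i+1}-y_i|\ge v_i\cdot(y_{i+1}-y_i)$ and summing by parts, we see that the defect of $(y_i)$ exceeds that of $(x_i)$ by at least
\[ \sum_i(v_{i-1}-v_i)\cdot(y_i-x_i). \]
By the reflection law and strict convexity, each term is positive unless $y_i=x_i$.

Put $\delta=\min\{D(e_{11}),D(e_{22})\}$. Take the part of a connection before its first collision with $O_3$, and follow it by its own reversal. This broken line has the itinerary of $e_{11}$ or $e_{22}$, so that part has defect at least $\delta/2$. The same holds for the part after the last collision with $O_3$, and any part in between has positive defect. Thus $D(e)\ge\delta$, and equality forces $e\in\{e_{11},e_{22}\}$. We call $e$ \emph{minimal} if $D(e)=\delta$.

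\step{Step 2: Matching cycles of connections.} We claim that $\ell=\wt\ell$, and that for all $k\ge3$ and all based connections $e_1,\dots,e_k$ of $\cD$ there are based connections $\wt e_1,\dots,\wt e_k$ of $\wt\cD$ with
\begin{equation}\label{eqn:cycle}
\sum_iG_{e_i}(I_i,I_{i+1})=\sum_iG_{\wt e_i}(I_i,I_{i+1}),\qquad \sum_im_i=\sum_i\wt m_i.
\end{equation}
We may assume $\tau_0\ge\wt\tau_0$. Indeed, the argument will show that equality holds, after which it applies in both directions.

Choose $\varepsilon>0$ with $k\varepsilon<1/2$. If $\wt\tau_0<\tau_0$, we also require $(1+k\varepsilon)\wt\tau_0<\tau_0$. Fix rationally independent numbers $1=r_1<\dots<r_k<1+\varepsilon$. For small $\eta>0$ and large $N$, consider gaps with $|a_i-Nr_i|<\eta N$. For each such $a$, choose a periodic orbit $\wt\gamma(a)$ of $\wt\cD$, not necessarily primitive, with the same $n$ and $L$ as $\gamma(a)$.

By \eqref{eqn:expansion}, $L-nd$ stays in a compact subset of $(0,\infty)$. Since the closest pair is unique, $\wt\gamma(a)$ meets $\wt O_3$ a bounded, nonzero number of times. These collisions cut it into \emph{runs} between $\wt O_1$ and $\wt O_2$. Along any sequence with $N\to\infty$, we can pass to a subsequence in which each run has constant length or length tending to infinity. By (D1), $\wt\gamma(a)$ is then built from fixed connections $\wt e_1,\dots,\wt e_{k'}$ with gaps $\wt a_j\to\infty$. Compare the two expansions \eqref{eqn:expansion}. The total defects agree, and all the leading corrections have the same sign, so
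\begin{equation}\label{eqn:gaps}
\wt\tau_0\,\wt a_j\ge\tau_0a_1-O(1)\quad\text{for every }j.
\end{equation}
Since $\sum\wt a_j=\sum a_i+O(1)$, we get $k'\le k$. It also follows that there is a constant $C$ such that, for large $N$, every run has length at most $C$ or at least $N/2$.

At least $cN^{k-1}$ of our vectors $a$ share one value of $n$. By \eqref{eqn:expansion} they give distinct lengths, because the first index at which two of them differ dominates the difference. On the other hand, only $O(N^{k-2})$ itineraries of period $n$ have a bounded number of runs, fewer than $k$ of which are longer than $C$. So some $\wt\gamma(a)$ has $k$ long runs. Letting $\eta\to0$ slowly, we obtain a sequence with $a/N\to r$ and $k'=k$.

Along this sequence, \eqref{eqn:gaps} gives $\wt a_j\le(1+k\varepsilon)a_1+O(1)$, and hence $\wt\tau_0=\tau_0$. Therefore
\[ \sum_ic_ie^{-\tau_0a_i}=\sum_j\wt c_je^{-\tau_0\wt a_j}+O(Ne^{-2\tau_0a_1}), \]
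where the error is negligible compared with each term. Pass to a subsequence and divide the $2k$ gaps into groups, so that differences are constant within a group and tend to $\pm\infty$ between groups. The terms in each group must cancel. The $a_i$ lie in different groups, so each is grouped with exactly one $\wt a_j$. Give the variable of $\wt\cL$ belonging to this gap the name $I_i$. Then
\[ \cL-\wt\cL=\sum_ia_i(\ell-\wt\ell)(I_i)+E(I_1,\dots,I_k), \]
where $E$ is analytic and does not depend on $N$.

Suppose that $\ell-\wt\ell$ and $E$ are not both zero. Each Taylor coefficient of $\cL-\wt\cL$ has the form $b+b'a_i$. At either minimizer we have $I_i=e^{-\tau_0r_iN+o(N)}$. By the independence of the $r_i$, a single monomial dominates there, so $\cL-\wt\cL$ has the same strict sign at both minimizers. This contradicts $\min\cL=\min\wt\cL$. Hence $\ell=\wt\ell$ and $E=0$.

Since $\kappa$ never vanishes, the mixed second derivatives in $E=0$ show that the matching of gaps preserves cyclic adjacency. After reversing $\wt\gamma$ if necessary, we may assume that it preserves the indices. Absorbing the even constants $\wt a_i-a_i$ by \eqref{eqn:gauge} gives \eqref{eqn:cycle}. Its terms of order at most two give
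\begin{equation}\label{eqn:loworder}
\begin{gathered}
\sum D(e_i)=\sum D(\wt e_i),\qquad \kappa(e_i)=\kappa(\wt e_i),\\
s(e_{i-1})u(e_i)=s(\wt e_{i-1})u(\wt e_i).
\end{gathered}
\end{equation}

\step{Step 3: Matching minimal connections.} Apply Step 2 to three copies of a minimal connection. This gives $\wt\delta\le\delta$, and by symmetry $\wt\delta=\delta$. So the three $\wt e_i$ are minimal, and two of them coincide. By the last identity in \eqref{eqn:loworder}, each $\wt e_{i-1}$ determines $\wt e_i$, so all three coincide.

Let $\Gamma_j$ and $\wt\Gamma_{j'}$ be the functions of the two matched connections. Then \eqref{eqn:cycle} reads
\[ \sum_i(\Gamma_j-\wt\Gamma_{j'})(I_i,I_{i+1})=\sum_ik_i\ell(I_i),\qquad \sum_ik_i=0. \]
The left side is cyclically symmetric, so all $k_i$ vanish. Thus $\Gamma_j-\wt\Gamma_{j'}$ has zero mixed derivative. Being symmetric, it has the form $g(I)+g(J)$, and the identity gives $g=0$.

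So the minimal connections of the two tables give the same set of functions. If each table has two minimal connections, the lemma follows. Otherwise we may assume that $\wt e_{11}$ is the only minimal connection of $\wt\cD$, that $e_{11}$ is minimal, and that $\Gamma_1=\wt\Gamma_1$.

\step{Step 4: The second connection.} Let $e$ be any connection of $\cD$, and apply Step 2 to $(e_{11},\dots,e_{11},e)$ with $k$ large. The connections $\wt e_1,\dots,\wt e_{k-1}$ lie in the finite set where $\kappa=\kappa(e_{11})$. Comparing total defects, we see that only boundedly many of them fail to be minimal. So one of them is $\wt e_{11}$, and then all are, by the last identity in \eqref{eqn:loworder}. Cancelling the terms $\Gamma_1$ in \eqref{eqn:cycle} and changing base points, we find a connection $\wt e$ with $G_{\wt e}=G_e$ and $\wt m=m$.

In particular, $\wt e$ has the same exit, entry and defect as $e$. Hence $\cD$ also has only one minimal connection, and the argument applies in the opposite direction. The two tables therefore have the same set of exits.

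Consider an increasing curve of collisions with $O_3$ as in (D3). By (D2) and (D3), the last trapped point going to $O_2$ has future $2,1,2,1,\dots$, and the first one going to $O_1$ has future $1,2,1,2,\dots$. No trapped point lies between them. Apply this to the images of the unstable axis. It shows that $u(e_{11})$ and $u(e_{12})$ are neighbors in the set of exits, as are $u(e_{21})$ and $u(e_{22})$, in an order which does not depend on the table.

Since $e_{11}$ is matched with $\wt e_{11}$, it follows that $e_{12}$ is matched with $\wt e_{12}$. Since $u(e_{21})=s(e_{12})$, the connection $e_{21}$ is matched with $\wt e_{21}$. Hence $e_{22}$ is matched with $\wt e_{22}$. Thus $\Gamma_2-\wt\Gamma_2$ is a multiple of $\ell(I)-\ell(J)$, and it vanishes because it is symmetric.
\end{proof}

We now construct the bridges by a continuity argument. Below, $c$ and $C$ denote positive constants independent of $I$.

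\begin{proof}[Proof of Lemma \ref{lem:bridges}]
\step{Step 1: Identities.} Differentiating $p=x\cdot v^\perp(\theta)$ gives $v^\perp(\theta)\cdot dx=-iK\sinh\sigma\,dw$, that is,
\begin{equation}\label{eqn:dx}
dx=\re(K\,dw)\,v(\alpha)+\tanh\sigma\,\im(K\,dw)\,v^\perp(\alpha).
\end{equation}
So (B1) and the symmetry already make $K$ real on $\partial R$. For a bridge, $x$ is a local diffeomorphism on $0<y<\pi$, and there $\rho_j\alpha_y=K\tanh\sigma>0$ on side $j$. Thus $\theta$ maps side $j$ of $R$ onto a graph $\sigma=\sigma_j(\alpha)$ over an interval $[\alpha_j^-,\alpha_j^+]$.

The form $v(\theta)\cdot dx=dq-p\,d\theta$ is closed. Let $S=\varphi+i\psi$ be its primitive with $S(0)=0$. Then $h=q-S$ is holomorphic, $dh=p\,d\theta$, and
\[ d\varphi=\cosh\sigma\;v(\alpha)\cdot dx,\qquad d\psi=\sinh\sigma\;v^\perp(\alpha)\cdot dx. \]
By \eqref{eqn:dx}, $\varphi$ equals $0$ on side 1 and a constant $\ell$ on side 2. Along the top and bottom of $R$ it is the arc length of $x$, so $\ell\ge d$. Likewise $\psi$ equals $0$ on the bottom and a constant $t$ on the top. Neither $\varphi$ nor $\psi$ has an interior critical point, and $x$ is open in the interior. Hence on $R$ we have
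\begin{equation}\label{eqn:bounds}
0\le\varphi\le\ell,\qquad 0\le\psi\le t,\qquad |x|\le C+\ell,
\end{equation}
and $0<\psi<t$ when $0<y<\pi$.

\step{Step 2: Small bridges and openness.} For small $I$ we have $\iota_1F_I(w)=F_I(-w)$ and $\iota_2F_I(w)=F_I(2\tau-w)$. So $\iota_jF_I=\overline{F_I}$ on side $j$, which is (B1). Put $A(\xi)=A_se^\xi+A_ue^{-\xi}$. A computation from \eqref{eqn:linear} shows that
\[ \frac{\sigma}{\sqrt I\sin y}\to A(\xi),\qquad K\to\frac{2}{A(\xi)^2}\qquad(I\to0). \]
Hence $F_I$ is a bridge. Also $dp\wedge d\theta=ds\wedge du=dw\wedge dI$.

Now let $F$ be any bridge. Let $\cW$ be the Banach algebra of series $\sum f_ke^{kw}$ with real coefficients and norm $\sum|f_k|e^{\varepsilon|k|}$. Write nearby maps as $F_-(w)+F_+(w-\tau)$, where $F_-,F_+\in\cW^2$ involve only $k\le0$ and $k>0$ respectively. For small $\varepsilon$, (B1) is an analytic equation in $(F_-,F_+,\tau)$ with values in $\cW^2$. It says that side $j$ is mapped into $\Sigma_j=\chi_j(\R\times i\R)$. Its linearization takes $(\dot F,\dot\tau)$ to $\dot F$ modulo $T\Sigma_1$ on side 1, and to $\dot F+\dot\tau F'$ modulo $T\Sigma_2$ on side 2.

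By (B2) and (B3), $F'$ has no zero. Choose a periodic holomorphic field $Z$ with $Z(\bar w)=\overline{Z(w)}$ and $(dp\wedge d\theta)(F',Z)=1$, and write $\dot F=aF'+bZ$. The plane $T\Sigma_j$ contains $iF'$, and by \eqref{eqn:chi} the form $dp\wedge d\theta$ is imaginary and nonzero on it. So it is given by
\[ \im b=0,\qquad \re a=g_j\re b, \]
with $g_j$ real, even and analytic. The linearized problem thus first prescribes $\im b$ as an odd function on both sides. It then prescribes $\re a$ as an even function, up to the constant $\dot\tau$ on side 2. By Fourier series, the first problem is solvable, uniquely up to a real constant, and the second is uniquely solvable for $(a,\dot\tau)$.

By the implicit function theorem, the solutions near $F$ form an analytic curve. They are bridges, since (B2) and (B3) are open conditions. The tangent to this curve has $b$ equal to a nonzero real constant. So there is a parameter $I$ with $dp\wedge d\theta=dw\wedge dI$. Let $(0,I_*)$ be the maximal interval to which the small bridges continue.

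On $(w,I)$-space, the form $dS-v(\theta)\cdot dx=p\,d\theta-dh$ is a multiple of $dI$, has differential $dw\wedge dI$, and vanishes along $w=0$. Therefore
\begin{equation}\label{eqn:dS}
dS=v(\theta)\cdot dx+w\,dI.
\end{equation}
At the corners of $R$ this gives $d\ell=\tau\,dI$ and $dt=\pi\,dI$. So $\ell$ is the function in the statement, and $t=\pi I$.

We also note that for every $I$,
\begin{equation}\label{eqn:arc}
\begin{gathered}
\text{some arc in $0<y<\pi$ joins the zeros of $\alpha$ on the two sides}\\
\text{and is mapped by $x$ homeomorphically onto $[0,d]$.}
\end{gathered}
\end{equation}
For small $I$, \eqref{eqn:linear} shows that $I^{-1/2}\im x$ is close to a negative function of $\xi$ times $\cos y$, and its zero set is such an arc. As $I$ increases, move each point of the arc so that $x$ stays fixed. By \eqref{eqn:dS}, both $\psi$ and $t-\psi$ increase, so the point never reaches the top or bottom of $R$. The endpoints stay on the sides. The other points cannot reach the sides, because $(0,d)$ misses the scatterers.

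\step{Step 3: Two estimates.} We claim that every bridge satisfies
\begin{gather}
\cosh\sigma\le C\ell,\label{eqn:upper}\\
\sigma_j(\alpha)\ge c\,\ell^{-1/2}\dist\bigl(\alpha,\{\alpha_j^-,\alpha_j^+\}+2\pi\Z\bigr).\label{eqn:lower}
\end{gather}

Going around $\partial R$, the derivative $\theta'$ is in turn positive, in the upper half-plane, negative, and in the lower half-plane. So $\theta$ has exactly one critical point in $R$, which is simple. Let $\alpha_*+i\sigma_*$ be the critical value. The gradient lines of $\sigma$ are level curves of $\alpha$. They enter $R$ through the top and bottom and leave through the sides. The two lines ascending from the saddle end on different sides, since $\alpha$ is injective on each side. The lines which end on side $j$ fill a region $R_j$, and $\theta$ maps $R_j$ bijectively onto
\[ \{0<\sigma\le\sigma_j(\alpha)\}\setminus\{\alpha=\alpha_*,\ \sigma\le\sigma_*\}. \]
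Each of the two lines descending from the saddle has $R_1$ on one side and $R_2$ on the other.

Let $f=\re h=x\cdot v(\alpha)\cosh\sigma-\varphi$, and let $\varphi_j\in\{0,\ell\}$ be the value of $\varphi$ on side $j$. As a function of $\theta$, $f$ is harmonic. By (B1), it agrees to first order with $H_j(\alpha)\cosh\sigma-\varphi_j$ along the graph of $\sigma_j$. The latter function has Laplacian $\rho_j\cosh\sigma$. Along a gradient line, \eqref{eqn:realpoint} gives
\[ d(f/\cosh\sigma)=-\varphi\,d(1/\cosh\sigma). \]
Integrating up to side $j$ and using \eqref{eqn:bounds}, we get
\begin{equation}\label{eqn:obstacle}
0\le H_j(\alpha)\cosh\sigma-f\le\ell\quad\text{on }R_j.
\end{equation}
At the lower end of a line in $R_1$ with $\alpha\ne\alpha_*$ we have $\sigma=0$, and the same integration gives $H_1-f\le\ell(1-1/\cosh\sigma_1(\alpha))$. At that point $|x-x_1(\alpha_1^\pm)|\le\varphi$ for one of the two signs, so $f\le x_1(\alpha_1^\pm)\cdot v(\alpha)$. Since $\partial O_1$ has positive curvature, \eqref{eqn:lower} follows for $j=1$. The case $j=2$ is its mirror image.

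To prove \eqref{eqn:upper}, we first bound $\sigma_*$. Glue the part of $R_1$ where $\alpha<\alpha_*$ to the part of $R_2$ where $\alpha>\alpha_*$, along a line descending from the saddle. This defines $f$ on part of the strip $0<\sigma<\sigma_*$. Extend it to the rest of the strip by $H_j\cosh\sigma-\varphi_j$, with $j=1$ on the left and $j=2$ on the right. The extension is $C^1$, and its Laplacian is $O(\cosh\sigma)$.

Suppose that $\cosh\sigma_*/\ell\to\infty$ along a sequence of bridges. Translate the critical value to $0$ and divide the extension by $\cosh\sigma_*$. By \eqref{eqn:obstacle}, a subsequence converges to the function equal to $H_1(\alpha_0+\alpha)e^\sigma$ for $\alpha<0$ and to $H_2(\alpha_0+\alpha)e^\sigma$ for $\alpha>0$, for some $\alpha_0$. This limit has bounded Laplacian, so it is $C^1$. That means $x_1(\alpha_0)=x_2(\alpha_0)$, which is impossible. Hence $\cosh\sigma_*\le C\ell$.

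Now let $\theta_0$ be a point on the graph of $\sigma_j$ with $\sigma_0=\im\theta_0\ge\sigma_*+2$. We use the nondegeneracy argument from the obstacle problem \cite{Caf}. On the part of the disc $|\theta-\theta_0|<1$ below the graph, the function
\[ \operatorname{sign}(\rho_j)\,(H_j\cosh\sigma-\varphi_j-f)-c\cosh\sigma_0\,|\theta-\theta_0|^2 \]
is strictly subharmonic if $c$ is small. It is nonpositive on the graph, and it vanishes at $\theta_0$ together with its gradient. If $c\cosh\sigma_0>\ell$, it is also negative on the circle by \eqref{eqn:obstacle}, which contradicts Hopf's lemma. So \eqref{eqn:upper} holds on the sides, and hence on $R$ by the maximum principle.

\step{Step 4: Reflection.} Consider a sequence of bridges on a half-disc whose diameter lies on side $j$. We allow $w$ to be translated and rescaled by a real factor. Suppose that $x$ is uniformly bounded and that $\alpha$ converges uniformly. We claim that on a smaller full disc with the same center, the bridges extend holomorphically in the form
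\begin{equation}\label{eqn:reflect}
p=x_j(\nu)\cdot v^\perp(\theta),
\end{equation}
where $\nu$ is holomorphic, and $\nu$ and $\re\theta$ stay close to the limit $\alpha_0$ of $\alpha$ at the center.

Take Euclidean coordinates $x=(x^1,x^2)$ with origin $x_j(\alpha_0)$ and first axis $v(\alpha_0)$. The slope $\mu=\tan(\theta-\alpha_0)$ and the intercept $b=x^2-\mu x^1$ of the line $F$ are holomorphic. On a half-disc where $|\alpha-\alpha_0|<\varepsilon$, we have $|\mu|\le1$. There $b$ is bounded, and it is $O(\varepsilon)$ on the diameter. By the two-constants theorem, $b=O(\sqrt\varepsilon)$ on a smaller half-disc. So the equation $b=x_j^2(\nu)-\mu x_j^1(\nu)$ has a unique holomorphic solution $\nu$ near $\alpha_0$. On the diameter, $\nu=\alpha$ is real and $\theta-\nu$ is imaginary. Schwarz reflection of these two functions proves the claim.

\step{Step 5: Compactness.} Suppose that $\ell$ stays bounded as $I\to I_*$. Then $\sigma$, $x$ and $p$ are bounded, by \eqref{eqn:bounds} and \eqref{eqn:upper}.

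If $\tau\to\infty$ along a sequence, then $\theta'\to0$ on the segment $\xi=\tau/2$, because $\sigma$ is bounded and vanishes for $y\in\pi\Z$. Integrating over this segment gives $\pi I=-\im\int p\,d\theta\to0$, which is false.

Suppose that $\tau\to0$ along a sequence, and put $W=(w-i\pi/2)/\tau$ and $Y=\im W$. The mean of $\sigma$ over a horizontal segment is bounded, and its $Y$-derivative $\alpha(1+iY)-\alpha(iY)$ is decreasing. So this derivative tends to $0$ locally uniformly. As $\alpha$ is monotone in opposite senses on the two sides, along a subsequence it tends to one constant $\alpha_0$ (mod $2\pi$) on both. The even reflection of $\sigma$ across the sides is superharmonic, with Riesz measure $2|d\alpha|$. Caccioppoli's inequality, with long cutoffs in $Y$, shows that $\theta'\to0$ in $L^2_{\mathrm{loc}}(\bbS)$. So $\alpha\to\alpha_0$ on suitable horizontal segments, and then locally uniformly by the maximum principle.

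By Step 4, a subsequence of the bridges converges near compact subsets of $\bbS$. In the limit $\theta=\alpha_0+i\sigma_0$ is constant, and $p$ equals the constant $x_j(\alpha_0)\cdot v^\perp(\theta)$ for both $j$. By \eqref{eqn:realpoint}, $\sigma_0=0$. From $S=q-h$ we then get $\ell\to H_2(\alpha_0)-H_1(\alpha_0)\le d$. This is false, since $\ell$ increases strictly from $d$.

So $\tau$ stays in a compact subset of $(0,\infty)$, and $I_*<\infty$ because $d\ell=\tau\,dI$. On the sides, $d\psi=\rho_j\sinh\sigma\,d\alpha$. Hence
\[ \int_R|\theta'|^2=\sum_j\int\sigma_j\,d\alpha\le Ct \]
is bounded. By the Courant--Lebesgue lemma, each point of a side is surrounded by a small semicircle, of radius bounded below, whose image under $\theta$ is uniformly short. The function $\psi=H_j'(\alpha)\sinh\sigma-\im h$ changes little between the ends of this semicircle. Since $\psi$ is monotone along the whole side, it is equicontinuous there. By \eqref{eqn:lower}, so is $\alpha$, and $\alpha$ is bounded by \eqref{eqn:arc}. Thus the harmonic functions $\alpha$ converge uniformly along a subsequence. By Step 4, the bridges converge on a neighborhood of the closed strip to a map $F$ satisfying (B1).

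\step{Step 6: The limit is a bridge.} In the limit, $\sigma\ge0$ on $R$ and $\rho_j\alpha_y\ge0$ on side $j$ of $R$. Since $t>0$, we have $\sigma>0$ in the interior. Hopf's lemma gives $\theta'\ne0$ on the open top and bottom. It also shows that a zero of $\sigma$ on an open side would force $\rho_j\alpha_y<0$. At a corner, $\theta$ minus its value has a real leading coefficient, and has order at most two because $\sigma\ge0$ on a quadrant. Order two would again give $\alpha_y$ the wrong sign. So (B2) holds, and the functions $K$ converge uniformly near the closed strip.

Suppose that $K(w_0)=0$ in the limit. Put $x_0=x(w_0)$, $\zeta=w-w_0$ and $g=p-x_0\cdot v^\perp(\theta)$. The holomorphic function $g$ is not identically zero, since $x$ is not constant. Let $k$ be its order at $w_0$. We have
\[ p'+q\theta'=g'+\theta'\,(i\tanh\sigma\,\re g-\coth\sigma\,\im g). \]
If $\sigma(w_0)\ne0$, then the leading term of $K$ is a nonzero multiple of $\zeta^{k-1}$, and $k\ge2$. If $\sigma(w_0)=0$, it is a nonzero multiple of
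\[ \frac1{\zeta-\bar\zeta}\Bigl(k\zeta^{k-1}-\frac{\zeta^k-\bar\zeta^k}{\zeta-\bar\zeta}\Bigr)=\sum_{j=0}^{k-2}(j+1)\zeta^j\bar\zeta^{\,k-2-j}, \]
and $k\ge3$. The roots of $\sum_j(j+1)X^j$ lie in the open unit disc, by the Enestr\"om--Kakeya theorem. So this term vanishes only at $\zeta=0$ and has winding number $k-2$.

In both cases the leading term is homogeneous and has positive winding number. If $w_0$ is not on a side, this is impossible, because the approximating functions $K$ have no zeros. If $w_0$ is on a side, then $\arg K$ increases by at least $\pi-o(1)$ along a small semicircle. The approximating functions are positive on the diameter and have no zeros in the half-disc, so for them the increase is $0$. This is again a contradiction, and (B3) holds.

By Step 2, the solutions near $F$ form one analytic curve of bridges, parametrized by $t/\pi$. It contains the approximating bridges, so it continues our family past $I_*$. This contradicts maximality, so $\ell\to\infty$.
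\end{proof}

The estimate \eqref{eqn:upper} also controls the bridges when $\ell$ is large.

\begin{proof}[Proof of Lemma \ref{lem:limit}]
Regard $x$ as a complex number, and put $\lambda=e^{i\theta}$, so that $|\lambda|\le1$ on $R$. The functions
\[ \eta=2i\lambda p=x-\lambda^2\bar x,\qquad \omega=\frac{ip-h}{\ell}=\frac{S-\lambda\bar x}{\ell} \]
are holomorphic, and $d\eta=2\ell\lambda\,d\omega$. By \eqref{eqn:upper}, the harmonic function $\Lambda=\log(C\ell)-\sigma$ is nonnegative for a suitable $C\ge1$. Let $\varpi$ be the harmonic measure of the top and bottom of $R$. The maximum principle and \eqref{eqn:bounds} give
\begin{equation}\label{eqn:three}
\Lambda\ge\varpi\log\ell,\qquad \log|\eta|\le C+\varpi\log\ell,\qquad \Bigl|\re\omega-\frac\xi\tau\Bigr|\le C\Bigl(\varpi+\frac1\ell\Bigr).
\end{equation}

Along the arc \eqref{eqn:arc}, $\varphi$ goes from $0$ to $\ell$ and $|d\varphi|\le\cosh\sigma\,|dx|$. So the arc contains a point $P$ with $\ell/3\le\varphi\le2\ell/3$ and $\cosh\sigma\ge\ell/(3d)$. Then $\Lambda(P)\le C$. By \eqref{eqn:three}, $\varpi(P)\le C/\log\ell$, and $1/4\le\xi(P)/\tau\le3/4$ when $\ell$ is large.

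Let $y_k=y(P)$ and $Y=\im W$. In the coordinate $W$, the rectangle is $-D^-\le Y\le D^+$, where $D^-=y_k/\tau$ and $D^+=(\pi-y_k)/\tau$. The usual estimates in a rectangle of width one are
\[ \varpi(P)\ge ce^{-\pi\min D^\pm},\qquad \varpi\le C\bigl(e^{-\pi(D^+-Y)}+e^{-\pi(D^-+Y)}\bigr). \]
The first gives $D^\pm\ge\frac1\pi\log\log\ell-C$. The second, together with \eqref{eqn:three}, shows that $\eta$ is locally bounded on $\bbS$ and that $d\omega/dW\to1$ in the interior.

A nonnegative harmonic function which is bounded at $P$ is locally bounded in $L^1$ up to the sides. The even reflection of $\Lambda$ across the sides is subharmonic. Hence $\Lambda$ is locally bounded on $\bbS$, and its Dirichlet integral is locally bounded by Caccioppoli's inequality. In particular $\lambda=O(1/\ell)$ and $x-\eta\to0$ on compact sets. Since $\alpha$ is monotone on the sides, the Courant--Lebesgue lemma and the maximum principle make $\alpha$ locally equicontinuous on $\bbS$.

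Subtract a multiple of $2\pi$ from $\theta$ so that $\alpha(P)$ is bounded. By \eqref{eqn:reflect}, along a subsequence $\theta-i\log\ell\to\Theta$ and $\eta\to z$ near every compact subset of $\bbS$. Then $x=(\eta+\lambda^2\bar\eta)/(1-|\lambda|^4)$ tends to $z$ with all derivatives, and $z'=2e^{i\Theta}$. By \eqref{eqn:upper}, $|z'|\ge c$. On side $j$ we have $z=x_j(\re\Theta)$, so $|\rho_j\,\partial_Y\re\Theta|=|z'|\ge c$.

The lower bound for $|z'|$ shows that the arcs \eqref{eqn:arc}, which pass through $P$, have bounded length in the coordinate $W$. They therefore converge along a subsequence. Since $\alpha=0$ at their ends, the multiples of $2\pi$ subtracted above were bounded and can be omitted. This proves (ii) and (iii).

The metric $|z'|\,|dW|$ on $\bbS$ is complete, and near side $j$ the map $z$ sends $\bbS$ to the outside of $O_j$. Consequently,
\begin{equation}\label{eqn:lift}
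\begin{gathered}
\text{if the normal ray from $x_1(\alpha)$ misses $O_2$, then it lifts under $z$,}\\
\text{starting at the point of side 1 where $\re\Theta=\alpha$.}
\end{gathered}
\end{equation}
The lifts for $\alpha=\pi$ and $\alpha=-\pi$ miss the arc in (iii) and lie on opposite sides of it. So $z$ is unbounded in both ends of $\bbS$. If $D^+-\frac1\pi\log\log\ell$ were unbounded, then \eqref{eqn:three} would give $\log|z|\le C+Ce^{-\pi Y}$, a contradiction. The same argument applies to $D^-$. This proves (i).

By \eqref{eqn:chi}, on side 1 we have
\begin{equation}\label{eqn:ovals}
\rho_1\cosh\sigma\,d\alpha\wedge d\sigma=dy\wedge dI.
\end{equation}
So the intervals $[\alpha_1^-,\alpha_1^+]$ and the functions $\sigma_1$ increase strictly with $I$, and $\Pi_{12}$ is an injective local diffeomorphism. The regions under the graphs shrink to $0$ as $I\to0$, and by (ii) they exhaust $\bbH$ as $I\to I_*$. Hence $\Pi_{12}$ is onto, $\theta_I(0)=\alpha_1^-\to-\infty$, and $\pi I=\int\rho_1\sinh\sigma_1\,d\alpha\to\infty$.
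\end{proof}

Next we carry the germ $\Gamma_1$ from the homoclinic orbit to the periodic orbit between $O_1$ and $O_3$, using the real parts of the bridges.

\begin{proof}[Proof of Lemma \ref{lem:transition}]
\step{Step 1: Real invariant curves.} In this step we ignore $O_3$. By \eqref{eqn:dx}, the curve $x(\xi)$, $0\le\xi\le\tau$, is locally convex, has tangent lines $F_I(\xi)$, and meets $O_1$ and $O_2$ perpendicularly at its ends. For $0\le\xi\le\tau$, let $c_I(\xi)$ be the collision with $O_1$ of the backward tangent ray from $x(\xi)$. Let $c_I^*(\xi)$ be the collision with $O_2$ of the forward tangent ray from $x(\tau-\xi)$. For $\xi\ge\tau$, put
\[ c_I(\xi)=Tc_I^*(\xi-\tau),\qquad c_I^*(\xi)=Tc_I(\xi-\tau). \]
Let $[0,\xi_I)$ be the maximal interval on which $c_I$ is defined with all collisions transverse.

By (B1) and Schwarz reflection, $\iota_1F_I(w)=F_I(-w)$ near $0$, and $\iota_2F_I(w)=F_I(2\tau-w)$ near $\tau$. So $c_I(\xi)=(\alpha,\beta)$ is analytic in $(I,\xi)$, and equals $\chi_1^{-1}F_I(-\xi)$ near $\xi=0$. By analytic continuation,
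\begin{equation}\label{eqn:realarea}
\rho_1\cos\beta\,d\alpha\wedge d\beta=dI\wedge d\xi.
\end{equation}

We claim that $\alpha_\xi<0$ and $\beta_\xi<0$ for $\xi>0$, and that $\beta\to-\pi/2$ as $\xi\to\xi_I$. For $\xi\le\tau$, write $x(\xi)=x_1(\alpha)+rv(\theta)$, where $\theta=\theta_I(\xi)=\alpha-\beta$. Differentiating gives
\[ \rho_1\cos\beta\,\alpha_\xi=-r\theta',\qquad \beta_\xi=\alpha_\xi-\theta',\qquad r_\xi=K+\rho_1\sin\beta\,\alpha_\xi. \]
Since $\theta'>0$ and $K>0$, and since $r=\beta=0$ initially, the stated signs follow. The mirror statement holds for $c_I^*$, and the signs persist for $\xi\ge\tau$ by (D2).

For $\xi\ge\tau$, let $(\alpha^*,\beta^*)$ be the preceding collision, with angles measured by $\chi_2$. Computing the direction of the flight from both of its ends gives
\[ |\beta|=|\beta^*|+|\alpha|+|\alpha^*|. \]
So along each trajectory, $|\beta|$ grows by at least $|\theta_I(0)|$ at every collision, and $\xi_I<\infty$. If $|\beta|$ stayed away from $\pi/2$ as $\xi\to\xi_I$, then all the collisions would converge to transverse ones, contradicting maximality. This proves the claim.

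\step{Step 2: Continuation along the normals of $O_3$.} Let $Q$ be the collision of $e_{11}$ just before $O_3$. It lies on the lower unstable branch, so $\beta(Q)<0$. Transport the normal coordinates to a neighborhood of $Q$ by the billiard map. By (D3), the points near $Q$ with $I>0$ have the form $c_I(\xi)$, with $(s,u)=(\sqrt Ie^{-\xi},\sqrt Ie^\xi)$.

Consider the collisions with $O_1$ whose outgoing ray meets $O_3$ perpendicularly. By (D2) and time reversal they form a curve of negative slope. It is connected, since the normal rays of $O_3$ which meet the interior of $O_1$ form an interval. Let $\cN$ be the arc of this curve from $Q$ to the collision $(\alpha_3,0)$ of the periodic orbit between $O_1$ and $O_3$. We determine $\alpha_3$ by continuity along $\cN$. Let $\iota_3$ be the involution which reflects the outgoing line at $O_3$ and reverses it. It is analytic near $\cN$ and fixes $\cN$ pointwise.

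We lift $\cN\setminus\{Q\}$ through the local diffeomorphism $(I,\xi)\mapsto c_I(\xi)$, starting near $Q$. Along $\cN$, $\alpha$ decreases and $\beta$ increases. So $I$ increases strictly, by \eqref{eqn:realarea} and Step 1. It stays bounded, because $\theta_I(0)\ge\alpha\ge\alpha_3$. Also $\xi$ stays away from $\xi_I$, because $|\beta|\le|\beta(Q)|$. Thus the whole arc lifts. The lift is an analytic graph $\xi=g(I)$, $0<I\le I_1$, where $I_1$ is the first zero of $g$.

In the coordinates $(I,\xi)$, the involution $\iota_3$ is an analytic germ along this graph. For small $I$ it is determined by $\ell$ and $\Gamma_1$, by \eqref{eqn:dG}. So $g=\wt g$ and $\iota_3=\wt\iota_3$ there. By analytic continuation, $I_1=\wt I_1$, and $\iota_3=\wt\iota_3$ near $(I_1,0)$.

Let $\Phi$ be the germ at $(\alpha_3,0)$ which takes $\chi_1^{-1}F_I(w)$ to $\wt\chi_1^{-1}\wt F_I(w)$, for $(I,w)$ near $(I_1,0)$. It is real analytic and symplectic, and it conjugates $\iota_1$ and $\iota_3$ to $\wt\iota_1$ and $\wt\iota_3$. So it carries the coordinates of Lemma \ref{lem:moser} for $(O_1,O_3)$ to such coordinates for $(\wt O_1,\wt O_3)$. The sign convention $A_s>0$ is respected, because $\Phi$ preserves the orientation of the curve $\beta=0$.

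Hence $\ell_{13}=\wt\ell_{13}$ near $0$, and the complexification of $\Phi$ matches the small bridges of these two pairs. Restricting it to real $\alpha$ and $\beta=i\sigma$ shows that the two maps in the statement agree on an open subset of $\bbH$. Both conclusions now follow from analyticity.
\end{proof}

It remains to let the action tend to infinity in Lemma \ref{lem:transition}.

\begin{proof}[Proof of Lemma \ref{lem:continue}]
Parametrize each family of bridges by its value of $\ell$, and let $\ell_k\to\infty$ be the sequence defining $z_2:=z$ and $\wt z_2:=\wt z$. After passing to a subsequence, the bridges of $(O_1,O_3)$ and $(\wt O_1,\wt O_3)$ with parameter $\ell_k$ also have limits $z_3$ and $\wt z_3$. For $j=2,3$, let $Y_j(\alpha)$ be the inverse of $Y\mapsto\re\Theta_j(iY)$, and define $b\colon\R\to\R$ by $\wt Y_2\circ b=Y_2$.

Using the bridge of $(O_1,O_j)$ with parameter $\ell$, put
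\[ M_j(\alpha,\ell)=\rho_1(\alpha)\sinh\sigma_1(\alpha)/\ell. \]
By \eqref{eqn:ovals}, $\partial_\ell(\ell M_j)=\tau^{-1}\partial_\alpha y$. Along any subsequence given by Lemma \ref{lem:limit}, both this quantity and $M_j$ converge to $\rho_1/|z'|=dY/d\alpha$, computed for that limit. Therefore, locally uniformly in $\alpha$ as $\ell\to\infty$,
\begin{equation}\label{eqn:slow}
c\le M_j\le C,\qquad \ell\,\partial_\ell M_j\to0.
\end{equation}

Fix $\alpha$. Let $\theta_k\in\bbH$ be the point with real part $\alpha$ on the graph of the $(O_1,O_2)$ bridge with parameter $\ell_k$. It lies on the graph of one $(O_1,O_3)$ bridge, with parameter $\ell_k^*\to\infty$, and
\[ \ell_kM_2(\alpha,\ell_k)=\ell_k^*M_3(\alpha,\ell_k^*). \]
By \eqref{eqn:slow}, $\ell_k^*/\ell_k$ is bounded above and below, and so $M_3(\alpha,\ell_k^*)-M_3(\alpha,\ell_k)\to0$. Hence $\ell_k^*/\ell_k\to Y_2'(\alpha)/Y_3'(\alpha)$.

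By Lemma \ref{lem:transition}, the point $\wt\Pi_{12}\Pi_{12}^{-1}(\theta_k)$ lies on the graphs of $\wt\cD$ with the same two parameters. Its real part tends to $b(\alpha)$, because $\wt y_k=y_k$. Repeating the computation for $\wt\cD$ gives
\[ \frac{Y_2'}{Y_3'}=\frac{\wt Y_2'\circ b}{\wt Y_3'\circ b}. \]
Since $\wt Y_2\circ b=Y_2$, the difference $\wt Y_3\circ b-Y_3$ is constant. After a vertical translation of the coordinate of $\wt z_3$, it is zero. Then $\wt z_2\circ z_2^{-1}$ and $\wt z_3\circ z_3^{-1}$ both send $x_1(\alpha)$ to $\wt x_1(b(\alpha))$, so they define the same germ along side 1.

The universal cover of $\C\setminus O_1$ is foliated by the normal rays from $x_1(\alpha)$, $\alpha\in\R$. No line meets all three scatterers, so each ray misses $O_j$ for some $j\in\{2,3\}$, and so do the nearby rays. By \eqref{eqn:lift} these rays lift under $z_j$, which continues the germ to a neighborhood of the ray. The continuations agree on overlaps, because they agree near $\partial O_1$.
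\end{proof}

\begin{thebibliography}{DDMO26}

\bibitem[BDKL20]{BDKL} P. B\'alint, J. De Simoi, V. Kaloshin and M. Leguil, \emph{Marked length spectrum, homoclinic orbits and the geometry of open dispersing billiards}, Comm. Math. Phys. 374 (2020).

\bibitem[BP23]{BP} J. Bohr and G. P. Paternain, \emph{The transport Oka--Grauert principle for simple surfaces}, J. \'Ec. polytech. Math. 10 (2023).

\bibitem[Caf98]{Caf} L. A. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. 4 (1998).

\bibitem[CM06]{CM} N. Chernov and R. Markarian, \emph{Chaotic Billiards}, Math. Surveys Monogr. 127, Amer. Math. Soc., 2006.

\bibitem[Cro90]{Croke} C. B. Croke, \emph{Rigidity for surfaces of nonpositive curvature}, Comment. Math. Helv. 65 (1990).

\bibitem[DDMO26]{DDMO} J. DeWitt, S. Durham, J. Marshall Reber and T. A. O'Hare, \emph{A finite Livshits theorem and local length spectrum rigidity}, arXiv:2609.23762.

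\bibitem[DKL23]{DKL} J. De Simoi, V. Kaloshin and M. Leguil, \emph{Marked length spectral determination of analytic chaotic billiards with axial symmetries}, Invent. Math. 233 (2023); arXiv:1905.00890.

\bibitem[GLP25]{GLP} C. Guillarmou, T. Lefeuvre and G. P. Paternain, \emph{Marked length spectrum rigidity for Anosov surfaces}, Duke Math. J. 174 (2025).

\bibitem[Hum26]{Humbert} T. Humbert, \emph{Local unmarked length spectrum rigidity for hyperbolic surfaces}, arXiv:2609.29188.

\bibitem[LM02]{LM} C. LeBrun and L. J. Mason, \emph{Zoll manifolds and complex surfaces}, J. Differential Geom. 61 (2002).

\bibitem[Mor91]{Morita} T. Morita, \emph{The symbolic representation of billiards without boundary condition}, Trans. Amer. Math. Soc. 325 (1991).

\bibitem[Mos56]{Moser} J. Moser, \emph{The analytic invariants of an area-preserving mapping near a hyperbolic fixed point}, Comm. Pure Appl. Math. 9 (1956).

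\bibitem[MT99]{MT} R. Magnanini and G. Talenti, \emph{On complex-valued solutions to a 2D eikonal equation. Part one: qualitative properties}, Contemp. Math. 238 (1999).

\bibitem[Ost22]{Ost} O. V. Osterman, \emph{On length spectrum rigidity of dispersing billiard systems}, arXiv:2208.12244.

\bibitem[Ota90]{Otal} J.-P. Otal, \emph{Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative}, Ann. of Math. 131 (1990).

\bibitem[Vig80]{Vig} M.-F. Vign\'eras, \emph{Vari\'et\'es riemanniennes isospectrales et non isom\'etriques}, Ann. of Math. 112 (1980).

\end{thebibliography}

\end{document}
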